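\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\dist}{dist}

\title{Topological stability of orbifolds among $\RCD$ spaces}
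\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $\RCD(K,n)$ space which is Gromov-Hausdorff close to a compact $n$-dimensional Riemannian orbifold is homeomorphic to it, provided that the singular strata have large codimension compared with $\log n$ and with the orders of the local groups. The singularities need not be isolated. As a consequence we get a sphere theorem for spherical orbifolds, and we show that such strata can never be smoothed under a lower Ricci bound without collapsing.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{CC} Cheeger and Colding proved that a closed $n$-manifold with Ricci curvature bounded below, and Gromov-Hausdorff close to a given closed Riemannian $n$-manifold, is diffeomorphic to it. This stability is the mechanism behind the sphere theorems of Honda-Mondello \cite{HM} for $\RCD$ spaces, and Kapovitch-Mondino \cite{KM} established it, up to homeomorphism, for all $\RCD(K,n)$ spaces. Charts at regular points are now known to be bi-Lipschitz \cite{OAI}. In all these results the model is \emph{smooth}.

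Under a lower bound on sectional curvature the model may be singular, by Perelman's stability theorem (see \cite{Ka}). For Ricci curvature there are such results in dimension three \cite{ST,BPS}, but from dimension four on the simplest orbifold points are unstable. The Eguchi-Hanson metric converges to $\R^4/\{\pm1\}$ under rescaling, and Anderson's examples \cite{An} show the same loss of topology in positive Ricci curvature. Zhou \cite{Zh} proved that the cone over any suitably rescaled spherical $3$-manifold is a non-collapsed limit of smooth manifolds. The obstructions to smoothing that we know of in the literature are either topological, like the cobordism obstruction of Colding-Naber \cite{CN}, or require the approximating metrics to be Einstein \cite{Oz,Ya}.

The purpose of this paper is to show that stability comes back in high codimension. Let $\Gamma\subset O(n)$ be finite. For $\gamma\in\Gamma$ let $\pi_\gamma$ be the orthogonal projection onto $\Fix(\gamma)^\perp$ and $m_\gamma$ its rank. Then $m(\Gamma)=\min_{\gamma\ne1}m_\gamma$ is the codimension of the singular set of $\R^n/\Gamma$. We call $\Gamma$ \emph{admissible} if it is trivial or if
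\begin{equation}\label{eq:adm}
m(\Gamma)\ \ge\ C_0\,\bigl(|\Gamma|+\log n\bigr)\log n ,
\end{equation}
where $C_0$ is an absolute constant fixed in the proof. Subgroups of admissible groups are admissible. Our main result is the following.

\begin{thmA}[Topological stability of orbifolds]\label{thm:A}
Let $O$ be a compact connected $n$-dimensional Riemannian orbifold whose local groups are admissible, and let $K\in\R$. There is $\epsilon>0$ such that every compact $\RCD(K,n)$ space $(X,d,\mathfrak m)$ with $d_{GH}(X,O)<\epsilon$ is homeomorphic to $O$.
\end{thmA}

The strata of $O$ may have positive dimension and may intersect. For instance, the theorem applies to the quotient of a closed manifold by an isometric involution whose fixed set has codimension at least $C(\log n)^2$. It also applies to the $k$-th symmetric product of any closed manifold whose dimension is large in terms of $k$. It follows from a local statement.

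\begin{thmA}[$\epsilon$-regularity at orbifold points]\label{thm:B}
For every admissible $\Gamma\subset O(n)$ and every $\epsilon>0$ there is $\delta>0$ with the following property. Let $(X,d,\cH^n)$ be an $\RCD(-\delta,n)$ space such that $B_{1/\delta}(x)$ is $\delta$-close to $B_{1/\delta}(0)\subset\R^n/\Gamma$ in the pointed Gromov-Hausdorff sense. Then:
\begin{enumerate}
\item every ball $B_r(y)$ with $y\in B_1(x)$ and $0<r\le1$ is $\epsilon r$-close to a ball of radius $r$ in $\R^n/H$ for some subgroup $H\subset\Gamma$;
\item there is an open embedding $f:B_1(x)\to\R^n/\Gamma$, whose image contains $B_{1/2}(0)$, with $|f(x)|<\epsilon$ and
$$C^{-1}d(y,y')^{1+\epsilon}\le d(f(y),f(y'))\le C\,d(y,y'),\qquad C=C(n,\Gamma).$$
Moreover $f(y)$ is a singular point if and only if the volume density of $X$ at $y$ is at most $9/10$.
\end{enumerate}
\end{thmA}

This can be seen as a Riemannian counterpart of Schlessinger's theorem \cite{Sch} that complex quotient singularities of codimension at least three admit no deformations. A lower Ricci bound also allows resolutions, and this is why $|\Gamma|$ appears in \eqref{eq:adm}. In fact Calabi's metrics show that Theorem \ref{thm:B} fails for some groups with $m(\Gamma)=2|\Gamma|$ (Remark \ref{rem:calabi}). Thus \eqref{eq:adm} is sharp up to the logarithmic factors. We do not know whether these can be removed.

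Spherical orbifolds are basic examples of the Einstein stratified spaces considered in \cite{BKMR,HM}. For stratified spaces we obtain:

\begin{corA}[Sphere theorem for orbifolds and non-smoothability]\label{cor:C}
\leavevmode
\begin{enumerate}
\item Let $G\subset O(n+1)$ be a finite group whose isotropy groups on $\s^n$ are admissible. Then every $\RCD(n-1,n)$ space sufficiently close to $\s^n/G$ is homeomorphic to $\s^n/G$.
\item Suppose that a stratified space, or any metric space, has a tangent cone $\R^n/\Gamma$ with $\Gamma$ admissible and non-trivial. Then it is not a non-collapsed limit of complete Riemannian $n$-manifolds with a uniform lower Ricci bound.
\end{enumerate}
\end{corA}

The obstruction in (2) is not topological (Remark \ref{rem:berger}). Finally, the equality case of the Bishop inequality extends to these cones.

\begin{corA}[Rigidity at infinity]\label{cor:D}
If an $\RCD(0,n)$ space $(X,d,\cH^n)$ has a tangent cone at infinity isometric to $\R^n/\Gamma$ with $\Gamma$ admissible, then $X$ is isometric to $\R^n/\Gamma$.
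\end{corA}

Let us describe the proof. A blow-up produces an $\RCD(0,n)$ space which has a $\Gamma$-cover outside some tubes of bounded width. Nothing is known inside the tubes. Colding's formula for the Green function \cite{Co} gives almost isometric equivariant harmonic coordinates $F$ on the cover, in the spirit of the coordinates at infinity of \cite{BKN}. We then make the tubes thinner by a definite factor, and iterate.

The point is that, in time $T$, heat moves away from a tube of radius $a$ and codimension $m$ by about $mT/a$, whereas Lipschitz functions fluctuate only by $\sqrt T$. When $m$ is large, the heat kernel based slightly \emph{inside} a tube therefore lives outside of it. Its image in $\R^n/\Gamma$ is a concentrated measure, and we show that such a measure has a centre at a regular point. This extends the cover into the tube. A maximum principle then restores the precision of $F$, so that errors do not accumulate.

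In Section 1 we recall the analytic tools, construct the cover and study concentrated measures on $\R^n/\Gamma$. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section 2. Section 3 contains the corollaries and the examples.

\section{Preliminary}

\subsection{Non-collapsed $\RCD$ spaces}
Unless stated otherwise, the reference measure is $\cH^n$. Differential inequalities are meant in the weak sense, and bounds on gradients hold almost everywhere. We use the following facts. Those which are local also hold on coverings of open subsets.

\begin{enumerate}[(R1)]
\item The Bishop-Gromov inequality holds, non-collapsed $\RCD(K,n)$ spaces with a lower volume bound form a compact class, and $\cH^n$ is continuous on this class \cite{DG}.
\item If $f$ is locally Lipschitz and $\Delta f\in H^{1,2}_{loc}$, then $\tr\Hess f=\Delta f$ and
$$\tfrac12\Delta|\nabla f|^2\ge|\Hess f|^2+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2 ,$$
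see \cite{Gi,Han,DG}. Along converging sequences of spaces, bounded harmonic functions subconverge locally uniformly and in $H^{1,2}_{loc}$, and the $L^2$ norm of the Hessian is lower semicontinuous \cite{AH1,AH2}.
\item The Poincar\'e, Harnack and mean value inequalities, the weak maximum principle, the Laplacian comparison and the Cheng-Yau estimate \cite{Ji} hold. There are cut-off functions with scale invariant bounds on the gradient and the Laplacian \cite{MN}. For $n\ge3$ the Green function of a non-collapsed ball is at most $Cd^{2-n}$, and that of an $\RCD(0,n)$ space with Euclidean volume growth is comparable to $d^{2-n}$ \cite{JLZ}.
\item On an $\RCD(0,n)$ space the heat kernel measures $\nu_{x,T}$ satisfy
$$\nu_{x,T}\Bigl(f\ge\int f\,d\nu_{x,T}+s\Bigr)\le e^{-s^2/4T},\qquad |\nu_{x,T}(A)-\nu_{y,T}(A)|\le\frac{d(x,y)}{2\sqrt T}$$
for every $1$-Lipschitz $f$ and every Borel set $A$ \cite{AGS,BGL}.
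\end{enumerate}

We also need a gradient estimate with a constant polynomial in $n$. On an $\RCD(0,n)$ space,
\begin{equation}\label{eq:grad}
\sup_{B_{r/2}(x)}|\nabla f|\le Cn\Bigl(r^{-1}\mathop{\mathrm{osc}}_{B_r(x)}f+r\sup_{B_r(x)}|\Delta f|\Bigr)
\end{equation}
with $C$ absolute. To see this, let $r=1$ and add to $f$ the function $y\mapsto\int_0^1\int_{B_1(x)}\Delta f\,d\nu_{y,s}\,ds$. By (R4) this function is Lipschitz and the Laplacian of the sum is Lipschitz. After subtracting a constant, apply (R2) and the maximum principle to $(1-d(x,\cdot)^2)^2|\nabla f|^2+Cnf^2$, using $\Delta d(x,\cdot)^2\le2n$.

\subsection{Covers of almost flat regions}
From now on $\Gamma$ is admissible and non-trivial, and $m=m(\Gamma)$. For the trivial group Theorem \ref{thm:B} is known \cite{CC,CJN,BNS}. Notice that $|\Gamma|\le m\le n$, and that $m$ is as large as we wish when $C_0$ is large.

A \emph{model} is a pointed space $(\R^n/H,z)$, where $H\subset\Gamma$ is a subgroup and $z$ is arbitrary. We put $\Sigma_H=\bigcup_{1\ne h\in H}\Fix(h)$. Models form a compact and scale invariant family. A ball $B_r(y)\subset X$ is \emph{$\eta$-flat} if there is a pointed $\eta$-Gromov-Hausdorff approximation from the ball of radius $1/\eta$ in $(X,r^{-1}d,y)$ to the corresponding ball in a model.

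Let $\lambda(y)$ be the supremum of the $r\le1$ for which $\cH^n(B_r(y))$ exceeds $9/10$ of the comparison volume, with $\sup\emptyset=0$. On a model, $\lambda$ is comparable to the minimum of $1$ and the distance to the singular set.

\begin{lemma}\label{lem:cover}
There are $\eta_0$ and $C$, depending on $n$ and $\Gamma$, such that the following holds for $\eta<\eta_0$. Let $X$ be an $\RCD(-\eta,n)$ space, and let $B_L(o)$, $L\ge10/\eta$, be $\eta$-close to a ball in $\R^n/\Gamma$. Let $w:B_L(o)\to[0,\eta]$ be $\frac1{100}$-Lipschitz, and assume that $B_r(y)$ is $\eta$-flat whenever $w(y)<r\le1$. Then there is a principal $\Gamma$-bundle $\tilde U$ over $U=\{\lambda>2w\}\cap B_{L/2}(o)$ with the following properties over $B_{L/4}(o)$.
\begin{enumerate}[(a)]
\item Consider a sequence of such data with $\eta\to0$, together with points $y$ and scales $r\le1$ such that $w(y)/r\to0$ and $(X,r^{-1}d,y)\to(\R^n/H,z)$. Over compact subsets of the regular part, $\tilde U$ subconverges to a disjoint union of copies of $\R^n\setminus\Sigma_H$, and the stabilizer of each copy acts as $H$.
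\item If $\lambda(x)>Cw(x)$, then $B_{\lambda(x)/C}(x)$ is evenly covered. If also $\lambda(x)<1/C$, there is a loop at $x$ in $\{\lambda>\lambda(x)/C\}$, of length at most $C\lambda(x)$, with non-trivial holonomy.
\item If $Cw\le a\le r\le1$ on $B_r(y)$, then $\{\lambda\le a\}\cap B_r(y)$ is covered by $C(r/a)^{n-m+1}$ balls of radius $a$, on which $\lambda\le Ca$.
\item If $w=0$, let $\tilde X$ be the completion of $\tilde U$ for its length metric. Then $\tilde X/\Gamma=X$ locally, and in the situation of (a) the rescalings of $\tilde X$ at lifts of $y$ converge to $\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By volume convergence, an approximation at scale $r$ relates $\lambda/r$ to the distance from the singular set, up to a bounded factor and an error tending to $0$ with $\eta$. Choose $\theta$ so small that the singular set in the unit ball of any model is covered by $\theta^{m-1-n}$ balls of radius $\theta/2$. Iterating this covering gives (c).

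By Arzel\`a-Ascoli, two approximations with comparable scales and centres differ, in the limit $\eta\to0$, by an isometry of models. This isometry lifts to $\R^n$, because $\R^n\setminus\Sigma_H$ is simply connected. Hence for each $\eps>0$ and $\eta$ small, the following notion is independent of the approximation. A loop of diameter at most $r/\eps$ in $\{\lambda>\eps r\}$ is \emph{$r$-trivial} if the image of a fine subdivision of it, under an approximation at scale comparable to $r$, lifts to a closed chain in $\R^n$.

Fix $\eps_1<1$ so that, where $w<r$, every point is within $r$ of $\{\lambda>\eps_1r\}$. Then fix $\eps\ll\eps_1$. For $r=2^{-i}$ we construct a bundle $\mathcal P_r$ over $U_r=\{\lambda>\eps r,\ w<r\}$ such that a loop of diameter at most $100r$ has trivial holonomy if and only if it is $r$-trivial. The ambient ball shrinks by $100r$ at each step. The bundle $\mathcal P_1$ is pulled back from $\R^n\to\R^n/\Gamma$.

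Given $\mathcal P_r$, attach to each $x\in U_{r/2}$ a point $x^*\in\{\lambda>\eps_1r\}$ within distance $r$, and a short path from $x$ to $x^*$ on which $\lambda/r$ is bounded below. Let the fibre over $x$ be that of $\mathcal P_r$ over $x^*$. Cut a path in $U_{r/2}$ into short pieces, with division points $x_k$. Replace each resulting path from $x_k^*$ to $x_{k+1}^*$ by a path in $U_r$ of diameter at most $15r$ whose lift to $\R^n$ has the same endpoints. This is possible if $\eps$ is small. By the property of $\mathcal P_r$, transport along the new path does not depend on the subdivision or on the replacements. This defines $\mathcal P_{r/2}$. It has the required property, and it agrees with $\mathcal P_r$ on $\{\lambda>\eps_1r\}$. The bundles thus glue to $\tilde U$.

The replacements preserve both holonomy and $r$-triviality. So, for any fixed $\eps'>0$ and $\eta$ small, the holonomy of $\tilde U$ detects exactly $r$-triviality on $\{\lambda>\eps'r\}$. This is (a), and (b) follows by compactness.

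Summing a geometric series, we also see that for $r>Cw$ any path in $\{\lambda>Cw\}$ can be pushed into $\{\lambda>\eps r\}$, by moving it at most $Cr$ and without changing the transport. Its endpoints move along paths of length at most $Cr$. If $w=0$, apply this at scales much smaller than the one in (a). Then the part of $\tilde X$ described in (a) becomes dense, and curves in $\tilde X$ converge to continuous lifts of curves in $\R^n/H$ which are not longer. Conversely, a segment of $\R^n$ is approximated by segments avoiding $\Sigma_H$. This proves the convergence in (d). By (c), the set $\{\lambda=0\}$ has zero capacity, so removing it does not change the length metric of $X$. Therefore $\tilde X/\Gamma=X$.
\end{proof}

\subsection{Concentrated measures on $\R^n/\Gamma$}
For $q\in\R^n$, the function $S_q(z)=\max_\gamma\langle\gamma z,q\rangle$ is $|q|$-Lipschitz on $\R^n/\Gamma$. These are the max filters of \cite{CIMP}, where random choices of $q$ are used to separate orbits. The difference $S_q(z)-S_q(z')$ is one of the at most $n^2$ numbers $\langle\gamma z-\gamma'z',q\rangle$. Hence for a standard Gaussian $q$,
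\begin{equation}\label{eq:anti}
\mathbb P\Bigl(|S_q(z)-S_q(z')|\ge\frac{d(z,z')}{4n^2},\ |q|\le2\sqrt n\Bigr)\ge\frac12 .
\end{equation}

\begin{lemma}[Centre of a concentrated measure]\label{lem:centre}
Put $\alpha=n^{-20000}$ and let $\sigma>0$. Let $\mu$ be a probability measure on $\R^n/\Gamma$ such that the $\sigma$-neighbourhood of any set of measure at least $1/5$ has measure at least $1-\alpha$. Assume that for $\mu$-almost every orbit and every $z$ in it,
\begin{equation}\label{eq:far}
|\pi_\gamma z|\ge\sigma\max\bigl(\sqrt{m_\gamma},\,10^6|\Gamma|\bigr)\qquad\text{for all }\gamma\ne1 .
\end{equation}
Then there are a point $p$ in the closed convex hull of the lifted support and a Borel section $Z:\R^n/\Gamma\to\R^n$ such that $|\gamma p-p|\ge10^4\sigma$ for all $\gamma\ne1$, and
\begin{equation}\label{eq:lump}
\mu\bigl(|\langle Z-p,e\rangle|>3\sigma\bigr)\le n^{-2}\qquad\text{for all unit vectors }e .
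\end{equation}
\end{lemma}

Notice that $|Z-p|$ may be of order $\sigma\sqrt n$, which can be much larger than $|\gamma p-p|$.

\begin{proof}
Let $\sigma=1$. Every $1$-Lipschitz function is within $1$ of its median outside a set of measure $2\alpha$. By \eqref{eq:anti} and Fubini, some ball of radius $n^3$ has measure at least $1-8\alpha$. We condition $\mu$ on this ball. The concentration property persists with $1/4$ and $2\alpha$.

Let $p$ minimize $V(q)=|q|^2-2\int S_q\,d\mu$, which is $\int d(q,z)^2d\mu$ up to a constant. Let $Z(z)$ be a lift of $z$ nearest to $p$. Then $|Z-p|\le3n^3$. Since $V(q)\le|q|^2-2\langle\int Z\,d\mu,q\rangle$ with equality at $p$, we get $\int Z\,d\mu=p$ and $V(p)=-|p|^2$. Put
$$d_\gamma=|\gamma p-p|,\qquad X_\gamma=\langle Z,p-\gamma p\rangle\ge0 .$$

\emph{Step 1. If $d_\gamma\ge10^4$, then $X_\gamma\ge d_\gamma^2/20$ outside a set of measure $2\alpha$.}
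We argue by descending induction on $d=d_\gamma$. Let $\Omega$ be the set where the claim holds for all $\beta$ with $d_\beta\ge5d$. Set
$$\varphi=S_p-S_{(p+\gamma p)/2}=\min_\beta\tfrac12(X_\beta+X_{\beta\gamma}).$$
Then $0\le\varphi\le X_\gamma/2\le d^2+2n^3d$, and minimality of $p$ gives $\int\varphi\,d\mu\ge d^2/8$.

Let $z\in\Omega$, let $z'$ have a lift $Z'$ with $|Z'-Z(z)|\le1$, and put $Y_\beta=\langle Z',p-\beta p\rangle$. Then $|Y_\beta-X_\beta(z)|\le d_\beta$ and
$$\varphi(z')=\min_\beta\tfrac12(Y_\beta+Y_{\beta\gamma})-\min_\beta Y_\beta .$$
If $d_\beta\ge5d$, both $X_\beta(z)$ and $Y_\beta$ are at least $d^2$. Otherwise they differ by at most $5d$. Therefore the values of $\min(\varphi,d^2/4)$ at $z$ and $z'$ differ by at most $10d\le d^2/1000$.

If $\mu(\varphi\le d^2/16)\ge1/2$, concentration would give $\varphi\le d^2/15$ outside a set of measure $2\alpha$. This contradicts the lower bound on the mean. So $\mu(\varphi\ge d^2/16)\ge1/2$, and concentration gives $\varphi\ge d^2/20$ outside a set of measure $2\alpha$.

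\emph{Step 2. We have $d_\gamma\ge10^4$ for all $\gamma\ne1$.}
Let $H$ be generated by the elements with $d_\gamma<10^4$. Let $\Omega$ now be the set where Step 1 holds for all $\beta\notin H$. For $z\in\Omega$ and $z'$ as above, $Y_\beta>0=Y_1$ for $\beta\notin H$. Hence
\begin{equation}\label{eq:modH}
Z(z')\in H\cdot\bar B_1(Z(z)).
\end{equation}
Suppose that $H\ne1$. Let $\pi$ be the projection onto $E=\Fix(H)^\perp$ and $k=\dim E$. Every element of $H$ is a word of length at most $|\Gamma|$ in the generators, so $|\pi p|\le10^4|\Gamma|$. By \eqref{eq:modH}, the law of $\pi Z$ on $E/H$ has the concentration property with $1/3$ and $2\alpha$. Let $\ell$ be the median of $|\pi Z|$. Since $H$ is generated by $\log_2|H|$ elements, \eqref{eq:far} gives $\ell\ge10^6|\Gamma|$ and $\sqrt k\le2\ell\sqrt{\log n}$.

Let $S^H_q$ be the max filters on $E/H$, and let $\xi$ be a standard Gaussian in $E$. By Fubini, at least half of the pairs $(z,z')$ in $E/H$ satisfy $|z|,|z'|\in[\ell-1,\ell+1]$ and
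$$\mathbb P\bigl(S^H_\xi(z)>S^H_\xi(z')+2|\xi|\bigr)\le20\alpha .$$
Fix such a pair and replace $\xi$ by $q=\xi+\tau z/\ell$, where $\tau=100\sqrt{\log n}$. By Cauchy-Schwarz, the probability becomes at most $(20\alpha)^{1/2}n^{6000}$. Thus we can choose $\xi$ such that $S_q^H(z)\le S_q^H(z')+2|q|$, such that $|\xi|\le2\sqrt k$, and such that all $|\langle\xi,hz\rangle|$ and $|\langle\xi,hz'\rangle|$ are at most $3\ell\sqrt{\log n}$. Then
$$\frac\tau\ell|z|^2\le\frac\tau\ell S^H_z(z')+6\ell\sqrt{\log n}+4\tau+4\sqrt k ,$$
which gives $S^H_{z/|z|}(z')\ge\ell/2$. Moreover $S^H_q\ge0$, because $H$-orbits in $E$ have barycentre $0$. So there is a unit vector $e\in E$ with $\int S^H_e(\pi Z)\,d\mu\ge\ell/5$. This yields
$$V\bigl(p-\pi p+\tfrac\ell5e\bigr)\le-|p-\pi p|^2-\ell^2/25<V(p),$$
a contradiction.

Now that $H=1$, \eqref{eq:modH} shows that $\langle Z,e\rangle$ is within $1$ of its median outside a set of measure $4\alpha$. This median is within $2$ of the mean $\langle p,e\rangle$, and \eqref{eq:lump} follows.
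\end{proof}

\section{Proof of main results}

Most of this section is devoted to the following statement, which is Theorem \ref{thm:B}(1).

\begin{theorem}\label{thm:flat}
Let $(X_i,x_i)$ be $\RCD(-\delta_i,n)$ spaces, with $\delta_i\to0$, converging to $(\R^n/\Gamma,0)$, and let $\eta>0$. For $i$ large, all balls $B_r(y)$ with $y\in B_1(x_i)$ and $0<r\le1$ are $\eta$-flat.
\end{theorem}

Let $F$ be an equivariant harmonic map from a $\Gamma$-cover of an open set to $\R^n$, and let $\rho$ be a function on this open set with $\Delta\rho=2n$. We write $F_v=\langle F,v\rangle$ and $\cG=(\langle\nabla F_i,\nabla F_j\rangle)_{ij}$. For $v\in\R^n$ and $\gamma\ne1$ we set
$$\psi=\rho-|F|^2,\qquad\rho_v=|F-v|^2+\psi,\qquad Q_v=4\rho_v-|\nabla\rho_v|^2,$$
$$\rho_\gamma=|\pi_\gamma F|^2+\psi,\qquad D=\min_{\gamma\ne1}\rho_\gamma/m_\gamma .$$
Symmetric expressions in the $\rho_\gamma$, such as $D$, descend to the base. The letter $e$ always denotes a unit vector. Since $\Delta\rho_v=2n$, (R2) gives, when $K=0$,
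\begin{equation}\label{eq:three}
\Delta|\nabla F_e|^2\ge0,\qquad\Delta Q_v\le0,\qquad\Delta\psi=2(n-\tr\cG).
\end{equation}
At a point where $F=v$ we have $Q_v=4\psi-|\nabla\psi|^2$. Given $R>1$, we put
$$\Err=\max\Bigl(\sup_e|\nabla F_e|^2-1,\ |\psi|,\ \sup_{|v|\le R^2}(-Q_v)\Bigr).$$

\subsection{Blow-up and coordinates at large scales}
In this subsection $C$ may depend on everything except $i$ and $R$.

\begin{proposition}\label{prop:start}
Assume that Theorem \ref{thm:flat} fails. Then there is an $\RCD(0,n)$ space $(X,o)$ with Euclidean volume growth, not isometric to a model, with the following property after $\Gamma$ is replaced by a subgroup. For a sequence $R\to\infty$ there is a pair $(F,\rho)$ as above over $B_{4R}(o)\cap\{\lambda>R^{1/200}\}$, with
$$|F|\le CR,\qquad\Err\le R^{-200}.$$
Here $\lambda$ is defined without the restriction $r\le1$, and Lemma \ref{lem:cover}(b),(c) hold at all scales larger than $C$.
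\end{proposition}

\begin{proof}
We may assume that $\eta$ is small in terms of $n$ and $\Gamma$.

\emph{Step 1. The blow-up.}
Let $\sigma_i(y)$ be the supremum of the $r\le1$ for which $B_r(y)$ is not $\eta$-flat. Choose $L_i\to\infty$ so slowly that $B_{2L_i}(x_i)$ is $o(1)$-close to the model ball, $\delta_iL_i^2\to0$, and $\eps_i=\sup_{B_{2L_i}(x_i)}\sigma_i$ satisfies $\eps_iL_i^2\to0$. The supremum of $\sigma_i-\eps_i(d(x_i,\cdot)-1)_+^2$ on this ball is positive. Choose $y_i$ where half of it is exceeded, and put $s_i=\sigma_i(y_i)$. Then $d(x_i,y_i)\le2$ and
$$\sigma_i\le w_i:=3s_i+2\eps_id(y_i,\cdot)^2\qquad\text{on }B_{L_i}(y_i).$$
Let $\tilde U_i$ be the cover given by Lemma \ref{lem:cover}. A subsequence of $(X_i,s_i^{-1}d,y_i)$ converges to an $\RCD(0,n)$ space $(X,o)$ with Euclidean volume growth. By the choice of $s_i$ it is not a model. The covers converge over $\{\lambda>C\}$.

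Keep one component of the limit cover, and call its stabilizer $\Gamma$ again; we do not change $m$. Every element of $\Gamma$ is now the holonomy of a fixed loop. Hence, by Lemma \ref{lem:cover}(a), at all large scales $R$ the cover is close to $(\R^n,0)$ away from the singular set, with $\Gamma$ acting as a subgroup of the original group. The error is as small as we like if $\eta$ is small. Along a sequence $R\to\infty$ this action is constant.

\emph{Step 2. Green functions.}
Fix $R$ large. Take a regular point of $X_i$ at distance between $30Rs_i$ and $40Rs_i$ from $y_i$, at which $\lambda\ge Rs_i/C$. Let $G$ be the Dirichlet Green function of $\tilde U_i$ with pole at a lift of this point, normalized like $|z|^{2-n}$. It is bounded by the Green function of the base, so $G\le Cd^{2-n}$, where $d$ is the distance to the pole in $X_i$. Put
$$u=G^{2/(2-n)},\qquad W=\frac{|\nabla u|^2}{4u},\qquad E=\Hess u-2Wg .$$
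Then $\Delta u=2nW$ and $\nabla W=E(\nabla u)/2u$. Applying (R2) to $|\nabla u|^2=4uW$ gives Colding's inequality \cite{Co}:
\begin{equation}\label{eq:colding}
\Delta\bigl(G(W-1)\bigr)\ge\tfrac12u^{-n/2}|E|^2-2\delta_iGW .
\end{equation}
We test it with the product of three cut-offs. The first removes the pole. The second, $\chi$, removes $\{\lambda\le Cw_i\}$ and satisfies $|\nabla\chi|^2+|\Delta\chi|\le Cw_i^{-2}$. The third equals $1$ on $B_{1/2}(y_i)$ and is supported in $B_1(y_i)$.

The blow-ups of $G$ at the pole converge to $|z|^{2-n}$. So the contribution of the first cut-off tends to $0$ as it shrinks.

Next consider a dyadic scale $\ell\in[Rs_i,1]$, and put $w=s_i+\eps_i\ell^2$. On the part of the support of $\nabla\chi$ where $d\approx\ell$, Cheng-Yau gives
$$GW=C|\nabla\log G|^2G^{\frac{n-4}{n-2}}\le Cw^{-2}\ell^{4-n}.$$
By Lemma \ref{lem:cover}(c), this part has volume at most $C\ell^n(w/\ell)^{m-1}$. So $\chi$ contributes at most $C\sum_\ell(w/\ell)^{m-5}\le CR^{5-m}+o(1)$.

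Finally, without rescaling, $G$ subconverges to a harmonic function on $\R^n\setminus\Sigma$, where $\Sigma$ is the singular set of the original group. The limit is bounded by $C\dist(\cdot,\mathcal O)^{2-n}$, where $\mathcal O$ is the orbit over $\lim y_i$. Therefore it equals $\sum_{a\in\mathcal O}c_a|z-a|^{2-n}$. Test the equation of $G$ with $\chi$ times a cut-off around one point of $\mathcal O$. The same dyadic sum shows that one $c_a$ is $1+O(R^{3-m})$ and the others are $O(R^{3-m})$. Away from $y_i$ we have $GW\le C\lambda^{-2}$, which is uniformly integrable. So the third cut-off contributes $O(R^{3-m})+o(1)$, and the curvature term in \eqref{eq:colding} contributes $o(1)$.

Rescaling and letting $i\to\infty$, we obtain a function $u$ on the cover of $X$ with
\begin{equation}\label{eq:E}
\int_{B_{20R}(o)\cap\{\lambda>C\}}u^{-n/2}|E|^2\le CR^{5-m}.
\end{equation}
The argument used to identify the limit also applies at scale $R$. It shows that $R^{-2}u$ is close to $|z-a|^2$ away from the singular set, where $a$ is the position of the pole.

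\emph{Step 3. Two tools.}
Let $a\ge C$ and let $G_X$ be the Green operator of $X$. The function
$$h_a=Ca^{-2}G_X\bigl(1_{\{\lambda\le Ca\}\cap B_{25R}(o)}\bigr)$$
is superharmonic and is at least $1$ on $\{\lambda\le2a\}\cap B_{20R}(o)$. By Lemma \ref{lem:cover}(c), $h_a\le C(a/\lambda)^{m-3}$. Let $f\le M$ be subharmonic over $B_{jR}(o)\cap\{\lambda>a\}$, with $2\le j\le20$. Then the maximum over each fibre of $(f-Mh_a)_+$, extended by zero, is subharmonic on $B_{jR}(o)$. By the mean value inequality,
\begin{equation}\label{eq:tool1}
f\le CM(a/\lambda)^{m-3}+CR^{-n}\int f_+\qquad\text{over }B_{(j-1)R}(o).
\end{equation}
Apply this to $f=cR^{2-n}-G$, with $c$ small. Its positive part is supported in a set of small relative volume. We get $u\approx R^2$ on $B_{19R}(o)\cap\{\lambda>C\}$. There $|\nabla u|+W\le CR^2$ by Cheng-Yau.

Let $\|\cdot\|$ be the $L^2$ norm for the measure $R^{-n}\cH^n$ over $B_{jR}(o)\cap\{\lambda>C\}$. We allow $j\ge8$ to decrease and $C$ to increase from line to line. If $|f|\le M$, then
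\begin{equation}\label{eq:tool2}
\|f-\bar f\|\le CR\|\nabla f\|+CMR^{(3-m)/2},
\end{equation}
where $\bar f$ is the mean of $f$ over the full preimage of a fixed evenly covered ball of radius $R/C$. Indeed, on this preimage the estimate follows by chaining boundedly many balls. For the rest, apply the Poincar\'e inequality of $X$ to $\chi\cdot(\sum_\gamma(f\circ\gamma-\bar f)^2)^{1/2}$.

\emph{Step 4. The coordinates.}
Call a quantity \emph{small} if it is $O(R^{C_1-m/2})$ with $C_1$ absolute. By \eqref{eq:E} and \eqref{eq:tool2}, $\|\Hess(u/\bar W)-2g\|$ is small. Take $n+1$ poles in general position. Linear combinations of the differences of the functions $u/(R\bar W)$, and of constants, give a map $\Lambda$ to $\R^n$ with $|\Lambda|+|\nabla\Lambda|\le CR$ and $\|\Hess\Lambda\|$ small. At scale $R$ it is close to the identity of the model.

Replace $\Lambda$ by $|\Gamma|^{-1}\sum_\gamma\gamma^{-1}\Lambda\circ\gamma$, which is equivariant. The mean $\bar\cG$ of its Gram matrix commutes with $\Gamma$ and is close to $I$. After multiplying by $\bar\cG^{-1/2}$, \eqref{eq:tool2} shows that $\|\cG-I\|$ is small.

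Let $F$ be the harmonic map over $B_{8R}(o)\cap\{\lambda>C\}$ with the boundary values of $\chi\Lambda$. Let $\rho$ solve $\Delta\rho=2n$ on $B_{8R}(o)$ with the boundary values of $|\chi\Lambda|^2$. Both $\Delta(\chi\Lambda)$ and $\Delta|\chi\Lambda|^2-2n$ are small in $L^2$. So $F-\chi\Lambda$ and $\rho-|\chi\Lambda|^2$ are small in $H^{1,2}$. Therefore $\cG-I$, $\psi$ and $Q_v$, for $|v|\le R^2$, are small in $L^1$.

On $B_{7R}(o)\cap\{\lambda>C\}$ we have $|F|+|\nabla F|+|\nabla\rho|\le CR$ and $|\rho|\le CR^2$. By \eqref{eq:three} and \eqref{eq:tool1}, since $m$ is large, $|\nabla F_e|^2-1$ and $-Q_v$ are at most $R^{-300}$ on $\{\lambda>R^{1/400}\}$. There $\psi+R^{-300}\rho$ is subharmonic. Then \eqref{eq:tool1} with $a=R^{1/400}$ bounds $\psi$ from above. The lower bound on $\psi$ comes from $Q_v$ with $v=F$.
\end{proof}

\subsection{Making the tubes thinner}
We keep the space $X$ of Proposition \ref{prop:start}. If the new group $\Gamma$ is trivial, then $\lambda\equiv\infty$ by Lemma \ref{lem:cover}(b), and this subsection is not needed.

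The following computation is where the codimension enters. We have $\Delta\rho_\gamma=2n-2\tr((I-\pi_\gamma)\cG)$. Wherever $\cG\le(1+n^{-3})I$ and $|\psi|+|\nabla\psi|^2\le n^{-2}(a+\rho_\gamma)$ for some constant $a\ge0$, this gives
$$2m_\gamma-1\le\Delta\rho_\gamma\le2n,\qquad|\nabla\rho_\gamma|^2\le5(a+\rho_\gamma).$$
Consequently
\begin{equation}\label{eq:barrier}
\Delta(a+\rho_\gamma)^{-\beta}\le-\beta m_\gamma(a+\rho_\gamma)^{-\beta-1}\qquad\text{for }0<\beta\le m/8 .
\end{equation}

Using the pair $(F,\rho)$ of Proposition \ref{prop:start}, define once and for all
$$U_*=B_{3R}(o)\cap\{\lambda>R^{1/100},\ D>R^{1/2}\}.$$
The function $\varphi=\sum_{\gamma\ne1}(R^{1/2}+\rho_\gamma)^{-200}$ satisfies $-\Delta\varphi\ge c\varphi^{201/200}$. Test this with $\chi\zeta^{402}$, where $\chi$ removes $\{\lambda\le R^{1/100}\}$ and $\zeta$ is a cut-off at scale $R$. H\"older's inequality gives $R^{-n}\int\chi\zeta^{402}\varphi^{201/200}\le CR^{-402}$. Hence
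\begin{equation}\label{eq:vol}
\cH^n\bigl(B_{3R}(o)\setminus U_*\bigr)\le CR^{n-300}.
\end{equation}

Let $\kappa=B\log n/m$, where $B$ is an absolute constant chosen below. Put $t_j=(1-\kappa)^jR^{1/10}$, and let $\mathcal B_j$ be the ball of centre $o$ and radius $3R-jR/(\log R)^2$. We only consider indices with $t_j\ge1/R$. Thus $j\le C\log R$ and $\mathcal B_j\supset B_{2R}(o)$.

\begin{definition}
A \emph{chart of index $j$} consists of an open set $U\subset\mathcal B_j$, a $\Gamma$-cover of $U$ and a pair $(F,\rho)$ over $U$ such that:
\begin{enumerate}[(i)]
\item $|\nabla F_e|^2\le1+n^{-3}$, $\ |\psi|+|\nabla\psi|^2\le n^{-3}t_j$, and $|F|\le(j+1)R^{3/2}$;
\item $D>t_j$ on $U$, and $D$ extends continuously to $\mathcal B_j$ by the value $t_j$;
\item $U\supset U_*\cap\mathcal B_j$, and on the latter set $D\ge R^{1/2}-j$ and $\Err\le(j+1)R^{-200}$.
\end{enumerate}
\end{definition}

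Proposition \ref{prop:start} gives a chart of index $0$ on $\{\lambda>R^{1/100},\ D>t_0\}$. To check (ii), note that Lemma \ref{lem:cover}(b) gives some $\gamma\ne1$ with $|\gamma F-F|\le C\lambda$. Hence $D\le C\lambda^2$.

\begin{proposition}\label{prop:step}
For $R$ large, if there is a chart of index $j$, then there is one of index $j+1$.
\end{proposition}

\begin{proof}
Write $t=t_j$, and put
$$T=20\kappa t,\qquad s=A\sqrt{T\log n},\qquad\sigma=2s .$$
The letter $N$ denotes powers of $n$ with absolute exponents. These exponents do not depend on the constants below, which are chosen in the following order.
\begin{itemize}
\item $\alpha$ is as in Lemma \ref{lem:centre}, $\alpha_1$ is a much smaller power of $n$, and $\alpha_2=\alpha_1^2$.
\item $A$ is so large that, by (R4), the $s$-neighbourhood of a set of $\nu_{x,T}$-measure at least $1/6$ has measure at least $1-\alpha_2/2$.
\item $B$ is so large that $s\le\kappa\sqrt{mt}/100$ and $n^{1-B/8}<\alpha_2/4$.
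\item $C_0$ is so large that $\kappa$ is small, $\sigma\le\sqrt t$ and $10^6|\Gamma|\sigma\le\sqrt{mt}$. This is what \eqref{eq:adm} provides.
\end{itemize}
In particular $t/n\le T\le t$. We shrink the ball at most ten times, each time by a tenth of $R/(\log R)^2$, without further mention.

\emph{Step 1. Barriers.}
Put $a_\gamma=(1+\kappa)m_\gamma t/\rho_\gamma$ and
$$h=\min\Bigl(1,\sum_{\gamma\ne1}a_\gamma^{m/8}\Bigr),\qquad\hat h=\min\Bigl(1,\sum_{\gamma\ne1}a_\gamma^{m/64}\Bigr),$$
extended by $1$ outside $U$. By \eqref{eq:barrier} both are superharmonic on $\mathcal B_j$, and $h\le\hat h$. Moreover
\begin{equation}\label{eq:strict}
-\Delta\hat h\ge t^{-1}\sum_{\gamma\ne1}a_\gamma^{m/32}\ge t^{-1}\max\bigl(h^{1/4},\hat h^2/n\bigr)\qquad\text{on }\{\hat h<1\}.
\end{equation}
The function $\sqrt D$ is $2/\sqrt m$-Lipschitz. So the $s$-neighbourhood of $\{h<1\}$ lies in $U$. Similarly $|\nabla\log h|\le\sqrt{m/t}$, so $h$ varies by a factor at most $n$ on balls of radius $\sqrt T$. On the unit neighbourhood of $U_*$ we have $h\le R^{-m/40}$.

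Let $P_\tau$ be the Dirichlet heat semigroup of $\mathcal B_j$. On the smaller balls, its kernel at time $T$ differs from $\nu_{x,T}$ by a mass less than $R^{-1000}$. The function $g=P_Th$ is superharmonic, and $g\le h$. Put
$$\Theta=t+n^9\Bigl(t\hat h+\int_0^TP_\tau h\,d\tau\Bigr).$$
The Laplacian of the integral is $g-h$, and $h\ge n^{-8}$ where $\hat h=1$. Together with \eqref{eq:strict}, this gives on $\{g<\alpha\}$
\begin{equation}\label{eq:Theta}
t\le\Theta\le Nt,\qquad-\Delta\Theta\ge h^{1/4},\qquad-\Delta\sqrt{t\Theta g}\ge g^{3/4}/N .
\end{equation}
The last inequality holds because the geometric mean is concave and increasing.

\emph{Step 2. Extension of the cover.}
Let $g(x)<\alpha$. Then $\Omega=\{h<1\}\cap B_{\sqrt R}(x)$ has $\nu_{x,T}$-measure at least $1-2\alpha$. Condition $\nu_{x,T}$ on $\Omega$, and let $\mu_x$ be its image in $\R^n/\Gamma$ under $F$. Geodesics of length $s$ issuing from $\Omega$ stay in $U$, where $F$ is locally $2$-Lipschitz. On $\Omega$ we have $|\pi_\gamma F|^2\ge m_\gamma t$. So Lemma \ref{lem:centre} applies to $\mu_x$, and gives a centre $p(x)\in\R^n/\Gamma$.

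We claim that
\begin{equation}\label{eq:coarse}
d(p(x),p(x'))\le6\sigma\qquad\text{if }d(x,x')\le\sqrt T .
\end{equation}
By (R4), the total variation distance between $\mu_x$ and $\mu_{x'}$ is less than $2/3$. Let $(p,Z)$ and $(p',Z')$ be given by the lemma, and let $e_\gamma$ be the direction of $\gamma p-p'$. There is a point at which $|\langle\gamma Z-\gamma p,e_\gamma\rangle|\le3\sigma$ and $|\langle Z'-p',e_\gamma\rangle|\le3\sigma$ for all $\gamma$. At this point $Z'=\gamma Z$ for some $\gamma$, and then $|\gamma p-p'|\le6\sigma$.

Next we claim that
\begin{equation}\label{eq:match}
d(p(x),F(x))\le4\sigma\qquad\text{if }h(x)<\alpha .
\end{equation}
Fix a lift $\tilde x$, let $e_\gamma$ be the direction of $\gamma p-F(\tilde x)$, and put $\theta^2=\log n/T$. On $U$ define
$$\varphi(y)=\min_{\tilde y}\sum_\gamma\cosh\bigl(\theta\langle F(\tilde y)-F(\tilde x),e_\gamma\rangle\bigr),$$
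the minimum being over the lifts of $y$. Then $\hat\varphi=\min(1,n^{-5}\varphi+h)$, extended by $1$, satisfies $\Delta\hat\varphi\le2\theta^2\hat\varphi$. So $P_T\hat\varphi(x)\le n^2(n^{-4}+\alpha)$. Hence most points $y$ have a lift with $|\langle F(\tilde y)-F(\tilde x),e_\gamma\rangle|\le6\sqrt{T\log n}\le\sigma$ for all $\gamma$. We conclude as before.

Distinct lifts of $p(x)$ are $10^4\sigma$ apart. So by \eqref{eq:coarse}, the set of pairs $(x,q)$ with $q$ a lift of $p(x)$ is a $\Gamma$-cover of $\{g<\alpha\}$. Local sections, on balls of radius $\sqrt T$, are given by nearest lifts. On $U$ we have $|\gamma F-F|\ge4|\pi_\gamma F|/|\Gamma|\ge10^6\sigma$. So by \eqref{eq:match} the new cover is identified with the old one over $\{h<\alpha\}$.

By a partition of unity we obtain a locally Lipschitz equivariant map $\Pi$ on the new cover which equals $F$ over $V=\{h<\alpha/2\}$, and whose oscillation on each of these local sections is at most $50\sigma$.

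\emph{Step 3. The new pair and rough bounds.}
Let $F'$ be the harmonic map over $\{g<3\alpha/4\}$, within the current ball, with the boundary values of $\Pi$. We claim that
\begin{equation}\label{eq:rough}
|F'-\Pi|\le N\sqrt t .
\end{equation}
Put $b=100\sigma/T$. Choose $b'=Nb$ so that $b'h^{1/4}\ge2nb$ within distance $2\sqrt T$ of the complement of $V$. Suppose that $M=\sup(F'_e-\Pi_e-b'\Theta)$ is positive. This function is subharmonic over $V$, so $M$ is almost attained at a point $x$ near the complement of $V$. On the local section through $x$, the function $F_e'-b'\Theta-b\,d(x,\cdot)^2$ is subharmonic. The maximum principle gives
$$M\le\max(M+50\sigma-bT,\ 50\sigma).$$
So $M\le50\sigma$, which proves \eqref{eq:rough}.

By \eqref{eq:grad} and (R4), $|\nabla F'|\le N$ on $\{g\le\alpha/2\}$. By the maximum principle on $V$, and \eqref{eq:grad} again,
\begin{equation}\label{eq:FF}
t^{-1/2}|F'-F|+|\nabla F'-\nabla F|\le Nh\qquad\text{on }V .
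\end{equation}

Let $\chi$ be a smooth function of $h$, equal to $1$ for $h\le1/4$ and to $0$ for $h\ge1/2$. Solve $\Delta\rho'=2n$ on $\{g<\alpha/2\}$ with the boundary values of $|F'|^2+\chi\psi$. We use primes for the quantities attached to $(F',\rho')$. On $V$ we have $\Delta(\psi'-\chi\psi)=2\tr(\cG-\cG')$. Elsewhere this Laplacian is bounded by $N$. In both cases its absolute value is at most $Nh$. Comparison with $\Theta$, and then \eqref{eq:grad}, give
\begin{equation}\label{eq:roughpsi}
|\psi'|+|\nabla\psi'|^2\le Nt\qquad\text{on }\{g<\alpha/3\}.
\end{equation}
The first of these bounds holds on all of $\{g<\alpha/2\}$. The function $\rho'-\rho$ is harmonic on $V$, and $|\rho'-\rho|\le R^3h$ on the boundary, hence everywhere. With \eqref{eq:FF}, this shows that on $U_*$ the quantities $D$ and $\Err$ change by less than $R^{-200}$.

\emph{Step 4. Recovering the precision.}
Let $f\le R^{10}$ be subharmonic over $\{g<\alpha/3\}$. Suppose that $f\le0$ where $g\ge\alpha/4$ and that $f\le0$ over $U_*$. The maximum of $f_+$ over each fibre, extended by zero, is subharmonic. By \eqref{eq:vol} and the mean value inequality at scale $R/(10\log^2R)$, we get $f\le R^{-200}$ on the next ball.

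We apply this three times, with suitable powers $N$ and $N'$. First take $f=|\nabla F'_e|^2-1-Ng-R^{-150}$. This gives
\begin{equation}\label{eq:sharp}
|\nabla F'_e|^2\le1+Ng+R^{-100}.
\end{equation}
Next take
$$f=\psi'+R^{-100}\rho'-N\sqrt{t\Theta g}-R^{-90},$$
which is subharmonic by \eqref{eq:three}, \eqref{eq:Theta} and \eqref{eq:sharp}. Finally, we have $\Delta g^{3/4}\le-\frac3{16}g^{-5/4}|\nabla g|^2$. Absorbing the cross term, we get $\Delta(|F'-v|^2g^{3/4})\le Ng^{3/4}$. Moreover $-Q'_v\le N(t+|F'-v|^2)$ by \eqref{eq:roughpsi}. So for $|v|\le R^2$ we can take
$$f=-Q'_v-N|F'-v|^2g^{3/4}-N'\sqrt{t\Theta g}-R^{-150}.$$
Choosing $v=F'(x)$ at each point $x$, we arrive at
$$|\psi'|+|\nabla\psi'|^2\le Nt\sqrt g+R^{-80}.$$
Recall that $t\ge1/R$. If $\alpha_1$ is a small enough power of $n$, then (i) holds for the index $j+1$ on $\{g<\alpha_1\}$.

\emph{Step 5. The tubes have shrunk.}
We claim that $D'(x)\le(1-\kappa)t$ whenever $g(x)=\alpha_2$. Suppose not. For $\tau\in[0,T]$ put
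$$b_\gamma=\frac{m_\gamma\bigl((1-2\kappa)t+\tau/2\bigr)}{\rho'_\gamma},\qquad\Psi(\cdot,\tau)=\min\Bigl(1,\ \sum_{\gamma\ne1}b_\gamma^{m/8}+\frac{2g}{\alpha_1}\Bigr),$$
with $\Psi=1$ where $g\ge\alpha_1$ or $D'\le0$. By \eqref{eq:barrier},
$$(\partial_\tau+\Delta)b_\gamma^{m/8}\le\frac m{4t}\,b_\gamma^{m/8}\bigl(\tfrac12-b_\gamma\bigr)_+\le\frac mt\,2^{-m/8}.$$
Since $b_\gamma(x,0)\le1-\kappa$, we obtain
$$\int\Psi(\cdot,T)\,d\nu_{x,T}\le n^{1-B/8}+2\alpha_1+nm2^{-m/8}+R^{-1000}<\tfrac1{10}.$$
So $D'>(1+8\kappa)t$ on a set of measure at least $9/10$.

Since $g(x)=\alpha_2$, we also have $h\le10\alpha_2$ on a set of measure at least $4/5$. There $|F'-F|\le n^{-2}\sqrt t$ by \eqref{eq:FF}. Hence $D>(1+7\kappa)t$ on a set of measure at least $1/2$. On the $s$-neighbourhood of this set, $D>(1+3\kappa)t$, and so $h\le n^{1-B/8}<\alpha_2/4$. This neighbourhood has measure at least $1-\alpha_2/2$. Therefore $g(x)<\alpha_2$, a contradiction.

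It follows that $(F',\rho')$, restricted to $\{g<\alpha_2,\ D'>t_{j+1}\}\cap\mathcal B_{j+1}$, is a chart of index $j+1$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Suppose that the theorem fails, and let $X$ be as in Proposition \ref{prop:start}. For each $R$ take the chart of the last index, so that $t\le2/R$, and let $R\to\infty$. We will show that $X$ is a model, which is a contradiction. If $\Gamma$ is trivial, use the pair of Proposition \ref{prop:start} and put $\hat h=0$.

First we show that $\hat h\to0$ in $L^1_{loc}$. Since $\hat h$ is bounded and superharmonic, its energy on any ball of radius $2$ in $B_R(o)$ is uniformly bounded. Testing \eqref{eq:strict} with a cut-off shows that $\{\delta<\hat h<1\}$ has measure at most $Ct/\delta^2$ in such a ball. So $\nabla(\hat h-\delta)_+\to0$ in $L^1$ for each $\delta>0$. By the Poincar\'e inequality, on each such ball $\hat h$ is close in $L^1$ to $0$ or to $1$, uniformly. Overlapping balls make the same choice, and the choice is $0$ near $U_*$. This proves the assertion.

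By Caccioppoli's inequality, $\chi=(1-2\hat h)_+\to1$ in $H^{1,2}_{loc}$. The same argument applies to the preceding index. So the right-hand side of \eqref{eq:sharp} tends to $1$ in measure.

Let $f_R:U\to\R^n/\Gamma$ be induced by $F$. For bounded Lipschitz $\varphi$, the functions $\chi\,\varphi\circ f_R$ are bounded in $H^{1,2}_{loc}$. Apply the Poincar\'e inequality to truncations of the $S_q$ and use \eqref{eq:anti}. We see that $f_R$ is locally bounded in measure around suitable base points. A subsequence of $\R^n/\Gamma$ with these base points converges to a model $\R^n/H$. By Rellich's theorem and the Sobolev-to-Lipschitz property, $f_R$ subconverges in measure to a $1$-Lipschitz map $f:X\to\R^n/H$.

Let $X^\circ$ be the preimage of the regular part. Test the equations $\Delta F=0$ and $\Delta\rho_v=2n$ with functions multiplied by $\chi$ and by a cut-off in the target. In the limit, the local lifts $\tilde f$ of $f$ on $X^\circ$ are harmonic and satisfy $\Delta|\tilde f|^2=2n$. Their Gram matrix is at most $I$ and has trace $n$, so it equals $I$. Such a map is a local isometry (see \cite[Section 3]{BNS}). Since $X$ is complete, paths can be lifted. So each component of $X^\circ$ covers $(\R^n\setminus\Sigma_H)/H$, and equals $(\R^n\setminus\Sigma_H)/H'$ for a subgroup $H'$.

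Finally let $\varphi=\sum_{\gamma\ne1}(a+\rho_\gamma)^{-1}$ with $a>0$, so that $-\Delta\varphi\ge c\varphi^2$ by \eqref{eq:barrier}. Testing with $\chi\zeta^4$, for a fixed cut-off $\zeta$, gives $\limsup_R\int\chi\zeta^4\varphi^2\le C$ with $C$ independent of $a$. Hence $\dist(f,\Sigma_H/H)^{-4}\in L^1_{loc}$, and $X\setminus X^\circ$ has zero capacity. By the Sobolev-to-Lipschitz property, $X^\circ$ is connected and $X$ is its completion for the length metric. Thus $X=\R^n/H'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Only (2) remains. By Theorem \ref{thm:flat} and scaling, Lemma \ref{lem:cover} applies with $w=0$, and with $\eta\to0$ as $\delta\to0$. Let $\tilde X$ be the branched cover.

A bounded harmonic function $u$ on $B_r(\tilde y)\cap\tilde U$ satisfies $|\nabla u|\le Cr^{-1}\sup|u|$ on $B_{r/2}(\tilde y)$. Indeed $|\nabla u|\le C/\lambda$ by Cheng-Yau. By Lemma \ref{lem:cover}(c), the set $\{\lambda=0\}$ is therefore removable for the subharmonic functions $u^2$ and $|\nabla u|^2$. Sum these over the fibres, in a component of the preimage of a ball of radius $r/C$. Then apply the Caccioppoli and mean value inequalities on $X$. Together with Lemma \ref{lem:cover}(d), this shows that as $\delta\to0$, bounded harmonic functions on rescaled balls of $\tilde X$ subconverge locally uniformly to harmonic functions on Euclidean balls.

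As in Proposition \ref{prop:start}, the Green functions of $\tilde U$ converge to the functions $|z-a|^{2-n}$. By Green's formula, linear functions on $B_3(0)$ are uniform limits of linear combinations of these, with $4\le|a|\le5$ and $a\notin\Sigma_\Gamma$. Averaging over $\Gamma$, we get an equivariant harmonic map $F$ over $B_3(x)$ which converges to the identity.

We now follow the transformation argument of Cheeger-Jiang-Naber \cite{CJN}. Fix $\theta=\theta(n)$ small, and then $\eps>0$ small. Suppose that $A\circ F:B_r(\tilde y)\to\R^n$ is an $\eps r$-isometry onto a ball, for some affine map $A$. We claim that, for $\delta$ small, the same holds at the scale $\theta r$ with a map $A'$ such that the linear part of $A'A^{-1}$ is $C\eps$-close to $I$. In a rescaled limit we have a harmonic map on the unit ball of $\R^n$ within $C\eps$ of an isometry. On $B_\theta(0)$ it is within $C\eps\theta^2$ of its first order Taylor polynomial. So the claim follows by contradiction.

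By induction such maps $A$ exist at all scales $r=\theta^k$, with linear part of norm at most $r^{-C\eps}$. Taking $r$ comparable to $d(\tilde y,\tilde y')$ gives
$$C^{-1}d(\tilde y,\tilde y')^{1+C\eps}\le|F(\tilde y)-F(\tilde y')|\le Cd(\tilde y,\tilde y').$$
By Lemma \ref{lem:cover}(d) and the intrinsic Reifenberg theorem \cite[Thm.A.1.2]{CC} (see also \cite{GV}), $\tilde X$ is a topological $n$-manifold over $B_2(x)$. So $F$ is an open embedding over $B_1(x)$. Being close to the identity, it covers $B_{1/2}(0)$. We let $f$ be the induced map.

The group $\Gamma$ acts freely on $\tilde U$. By Lemma \ref{lem:cover}(b), every other point of $\tilde X$ has a non-trivial stabilizer. Thus $f(y)$ is singular exactly when $\lambda(y)=0$, that is, when the density at $y$ is at most $9/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $(X_i,d_i,\mathfrak m_i)$ be compact $\RCD(K,n)$ spaces converging to $O$. As in \cite{HM}, for $i$ large their essential dimension is $n$ by lower semicontinuity \cite{Ki}. Then $\mathfrak m_i$ is a multiple of $\cH^n$ by \cite{Ho}.

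Apply Theorem \ref{thm:B}, at a small fixed scale, around each point of $O$. The embeddings $f_i$ are uniformly bi-H\"older, so they subconverge to an embedding $f$ of a ball of $O$. On a smaller ball, the maps $f_i^{-1}\circ f$ are open embeddings into $X_i$ which are $o(1)$-close to the given Gromov-Hausdorff approximations. Finitely many of their images cover $X_i$. In particular $X_i$, like $O$, is a space with multiple conic singularities.

We now use Perelman's gluing theorem (see \cite[Section 4]{Ka}). It concerns uniformly locally connected spaces of this kind, of the same dimension, converging to a compact one. It states that if such local open embeddings exist around every point of the limit, then the spaces are eventually homeomorphic to the limit. Hence $X_i$ is homeomorphic to $O$ for large $i$ along the subsequence, which proves the theorem.
\end{proof}

\section{Application to stratified spaces}

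A Riemannian orbifold without reflections is a stratified space, whose links are spherical orbifolds. When $G$ is as in Corollary \ref{cor:C}, the quotient $\s^n/G$ has $\mathrm{Ric}\equiv n-1$ on its regular set and no stratum of codimension $2$. It is an $\RCD(n-1,n)$ space by \cite{BKMR}.

\begin{proof}[Proof of Corollary \ref{cor:C}]
Part (1) is a special case of Theorem \ref{thm:A}. For (2), suppose that the space is such a limit. By a diagonal argument, $\R^n/\Gamma$ is a limit of smooth $n$-manifolds with $\mathrm{Ric}\ge-\delta_i$, where $\delta_i\to0$. By Theorem \ref{thm:B}(2), the point $f^{-1}(0)$ has density at most $9/10$. This is impossible on a smooth manifold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Apply Theorem \ref{thm:flat} to the blow-down sequence. For every $o\in X$ and every $\eta>0$, the ball $B_1(o)$ is $\eta$-flat. Since models form a compact family, $X$ is isometric to some $\R^n/H$. This is a cone, so it coincides with its tangent cone at infinity. If $\Gamma$ is trivial, the statement is the equality case of the Bishop inequality \cite{DG}.
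\end{proof}

\begin{remark}\label{rem:calabi}
The term $|\Gamma|$ in \eqref{eq:adm} is necessary. For $\ell\ge2$, Calabi \cite{Ca} constructed a complete Ricci flat metric on the line bundle $\mathcal O(-\ell)\to\mathbb{CP}^{\ell-1}$, asymptotic to $\mathbb C^\ell/\mathbb Z_\ell$. Take its product with $\R^{n-2\ell}$. We see that Theorem \ref{thm:B}, Corollary \ref{cor:C}(2) and Corollary \ref{cor:D} fail for a group with $m(\Gamma)=2|\Gamma|$.
\end{remark}

\begin{remark}\label{rem:berger}
Stability depends on the metric of the cone, and not only on its bi-Lipschitz type. Let $2\le k\le\ell$ and $c=k/\ell$. Write the round metric of $\s^{2\ell-1}/\mathbb Z_k$ as $\vartheta^2+g_{FS}$, where $\vartheta$ is the contact form. Consider the following variant of Calabi's metric:
$$\frac{dr^2}{1-r^{-2\ell}}+(1-r^{-2\ell})\,c^2r^2\vartheta^2+c\,r^2g_{FS},\qquad r>1 .$$
It extends smoothly to $\mathcal O(-k)$, and its Ricci tensor is $2(\ell-k)g_{FS}\ge0$. Its product with $\R^j$ blows down to a non-collapsed Ricci limit space which is bi-Lipschitz to $\R^j\times\mathbb C^\ell/\mathbb Z_k$. When $\ell$ is large in terms of $k$ and $j$, this flat cone itself is not such a limit, by Corollary \ref{cor:C}.
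\end{remark}

\end{document}
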